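\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\hc}{\widehat c}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[The optimal Miyaoka inequality for nef anticanonical divisors]
{Positive subalgebroids and the optimal Miyaoka inequality
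for varieties with nef anticanonical divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective variety of dimension $n\geq 2$ with canonical
singularities and with $-K_X$ nef. We prove that the class
$36\,\hc_2(X)-11\,c_1(X)^2$ is non-negative on every product of $n-2$ nef
divisors. The ratio $36/11$ is optimal in each dimension. In particular, every
terminal weak Fano variety satisfies
$c_1^n\leq\frac{36}{11}\,c_2\cdot c_1^{n-2}$. The constant $3$, conjectured
by Iwai, Jiang and Liu, fails in all dimensions $n\geq3$. The main step is a
sharp bound for the degree of the positive Lie subalgebroids of rank two in the
canonical extension of $T_X$. We obtain it from the log minimal model program
on their leaves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article compares the first two Chern classes of a projective variety $X$
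whose anticanonical divisor is nef. When it is $K_X$ that is nef, Miyaoka
\cite{Mi} proved that $3c_2-c_1^2$ is non-negative on products of nef
divisors. On the anticanonical side the tangent sheaf may have very positive
subsheaves, and the best constant depends on how positive they can be. These
subsheaves define algebraic foliations. We will see that the constant is
decided by the foliations whose leaves are curves or surfaces.

We work over $\bC$. A klt variety $X$ has quotient singularities in codimension
two, so it has an orbifold second Chern class $\hc_2(X)$. This is the usual
class $c_2(X)$ if $X$ is smooth in codimension two, for instance if $X$ is
terminal.

\smallskip
\noindent Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be a projective variety of dimension $n\geq2$ with canonical
singularities, such that $-K_X$ is nef. Then
\begin{equation}\label{ineq}
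c_1(X)^2\cdot H_1\cdots H_{n-2}\ \leq\
\frac{36}{11}\ \hc_2(X)\cdot H_1\cdots H_{n-2}
\end{equation}
for all nef $\bQ$-Cartier divisors $H_1,\dots,H_{n-2}$. For every $n\geq2$,
the constant $36/11$ is the smallest possible.
\end{theorem}

\noindent Inequalities of this kind go back to Kawamata \cite{Ka1}, who used
one to bound the terminal Fano threefolds of Picard number one. The
non-negativity of the right-hand side of \eqref{ineq} is due to Ou \cite{Ou};
see \cite{IMM} for the orbifold setting and the case where it vanishes.
Iwai, Jiang and Liu \cite[Corollary 1.7]{IJL} showed that the terminal
\emph{weak Fano} varieties of dimension $n$ (those with $-K_X$ nef and big)
satisfy
\begin{equation}\label{KM}
c_1(X)^n\leq b\cdot c_2(X)\cdot c_1(X)^{n-2}
\end{equation}
for some $b$ depending only on $n$. They obtained $b=81648$ for $n=3$, and
conjectured that one can take $b=3$ \cite[Remark 1.8]{IJL}. H.~Liu and J.~Liu
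asked for an effective value of $b$, and for the smallest one. For
$\bQ$-factorial varieties of Picard number one they obtained $b=4$ in all
dimensions \cite{LL1}, and $b=3$ in dimension three \cite{LL2}.

The closest earlier work is the recent preprint \cite{Liu} of H.~Liu. It
establishes an unconditional inequality of Kawamata--Miyaoka type for varieties
with nef anticanonical divisor. It also uses the canonical extension of $T_X$
to refine this inequality for canonical Fano varieties of Picard number one.
Thus neither the existence of an inequality nor the use of the canonical
extension originates here. What Theorem \ref{main} adds is the optimal
constant, with no restriction on the Picard number or on the polarizations.

\smallskip
Let $b_n$ be the smallest $b$ such that \eqref{KM} holds for all terminal weak
Fano varieties of dimension $n$. Theorem \ref{main} and a few toric examples
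locate $b_n$ in a short interval, and they disprove the conjecture of
\cite{IJL}.

\begin{corollary}\label{terminal}
For every $n\geq3$ we have $3<b_n\leq36/11=3.272\ldots$. For $n\geq5$ we have
moreover $b_n>3528/1091=3.233\ldots$.
\end{corollary}

\noindent We do not determine the exact value of $b_n$.

\smallskip
A part of the proof applies to worse singularities. Recall that $X$ is
\emph{$\varepsilon$-lc} if all its log discrepancies are at least
$\varepsilon$. Here $0<\varepsilon\leq1$, and $\varepsilon=1$ means canonical.

\begin{theorem}\label{eps}
Let $X$ be an $\varepsilon$-lc projective variety of dimension $n\geq2$, such
that $-K_X$ is nef. Then \eqref{ineq} holds with
$(1+\varepsilon)^2/\varepsilon$ in place of $36/11$.
\end{theorem}

\noindent For $\varepsilon=2/m$, with $m\geq2$ an integer, this constant is
optimal up to a factor $1+\varepsilon/4$; see Example \ref{cone}.

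\smallskip
Both theorems follow from a bound on slopes. The \emph{canonical extension}
$$0\to\cO_X\to\cE\to T_X\to0$$
is the extension defined by $c_1(X)$. It was introduced in the study of Fano
manifolds by Tian \cite{Ti}. It has the same Chern classes as $T_X$, and it
carries a Lie bracket. We call \emph{subalgebroid} a saturated subsheaf of
$\cE$ which is closed under this bracket.

\begin{theorem}\label{slope}
Let $X$ be an $\varepsilon$-lc projective variety of dimension $n\geq 2$ with
$-K_X$ nef, and let $\alpha$ be a product of $n-1$ ample classes. Let
$\cG\subset\cE$ be a subalgebroid such that $\cG\cap\cO_X=0$ and
$\mu_{\alpha,\min}(\cG)>0$.
\begin{enumerate}
\item If $\cG$ has rank one, then
$c_1(\cG)\cdot\alpha\leq\frac1{1+\varepsilon}\,c_1(X)\cdot\alpha$.
\smallskip
\item If $\cG$ has rank two and $X$ is canonical, then
$c_1(\cG)\cdot\alpha\leq\frac56\,c_1(X)\cdot\alpha$.
\end{enumerate}
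\end{theorem}

\noindent Part (1) is a version of the estimate for foliations of rank one
found in \cite{LL1}. Part (2) is the one that yields the sharp constant.

The surface $X=\bP(1,2,3)$ shows how the argument works. Here
$\cE=\cO(3)\oplus\cO(2)\oplus\cO(1)$, and the three slopes are the fractions
$\frac12,\frac13,\frac16$ of the total degree. The sum of their squares is
$\frac7{18}$, so that $c_1^2-2\hc_2=\frac7{18}c_1^2$. This is equality in
\eqref{ineq}. For an arbitrary $X$, Bogomolov's inequality bounds
$c_1^2-2\hc_2$ in terms of the sum of the squares of the slopes of $\cE$.
Theorem \ref{slope} then shows that these slopes are no more unbalanced than
on $\bP(1,2,3)$, except in one case where a better estimate is available.

\medskip
\noindent\emph{Structure of the text.}

Section 2 relates orbifold Chern classes to slopes, and describes the canonical
extension.

Section 3 reduces Theorem \ref{slope} to two statements about the leaves of
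the foliation defined by $\cG$. The reduction uses the algebraicity and
semipositivity theorems of Campana and P\u aun.

Section 4 proves these two statements.

Section 5 derives the inequalities of Theorems \ref{main} and \ref{eps}.

Section 6 contains the examples. They complete the proofs of Theorem
\ref{main} and Corollary \ref{terminal}.

\section{Slopes and orbifold Chern classes}

In this section $X$ is a klt projective variety of dimension $n\geq2$. We use
the terminology of \cite{KM}.

\subsection{Slopes}\label{slopes}

Let $\alpha$ be a product of $n-1$ ample $\bQ$-divisor classes. The slope of a
non-zero torsion-free sheaf $\cV$ is $c_1(\cV)\cdot\alpha/\operatorname{rk}\cV$.
By \emph{the slopes of $\cV$} we mean the sequence
$$\mu_1\geq\dots\geq\mu_r,\qquad r=\operatorname{rk}\cV,$$
of the slopes of its Harder--Narasimhan quotients, each one repeated according
to its rank. Their sum is $c_1(\cV)\cdot\alpha$. The first one,
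$\mu_{\alpha,\max}(\cV)$, is the largest slope of a subsheaf. The last one,
$\mu_{\alpha,\min}(\cV)$, is the smallest slope of a torsion-free quotient.

If $\pi:\wt X\to X$ is a resolution, then $\pi^*\alpha$ is a movable class, and
$D\cdot\pi^*\alpha=\pi_*D\cdot\alpha$ for every divisor $D$ on $\wt X$. Hence a
torsion-free sheaf on $\wt X$ which agrees with $\cV$ outside the exceptional
locus has the same slopes as $\cV$.

\subsection{Orbifold Chern classes}\label{chern}

We fix ample $\bQ$-divisors $L$ and $H_1,\dots,H_{n-2}$, and we put
$$\Theta:=H_1\cdots H_{n-2},\qquad\alpha:=L\cdot\Theta.$$
For a reflexive sheaf $\cV$ and for Weil divisors $D,D'$, the numbers
$\hc_2(\cV)\cdot\Theta$ and $D\cdot D'\cdot\Theta$ are computed on a general
complete intersection surface, viewed as an orbifold. They are multilinear in
the $H_i$, and $\hc_2$ vanishes in rank one. We will use three standard facts,
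for which we refer to \cite[\S2]{Ka2} and \cite[\S2]{IMM}.

\begin{enumerate}
\item[(C1)] Let $0\to\cV'\to\cV\to\cQ\to0$ be exact, with $\cV$ reflexive and
$\cQ$ torsion-free. Then
$$\hc_2(\cV)\cdot\Theta\geq
\big(\hc_2(\cV')+\hc_2(\cQ^{**})+c_1(\cV')\cdot c_1(\cQ)\big)\cdot\Theta,$$
with equality if the sequence is locally split.
\smallskip
\item[(C2)] (Bogomolov's inequality.) If $\cV$ is reflexive of rank $r$ and
$\alpha$-semistable, then
$\big(2r\,\hc_2(\cV)-(r-1)c_1(\cV)^2\big)\cdot\Theta\geq0$.
\smallskip
\item[(C3)] (Hodge index theorem.) For every Weil divisor $D$ we have
$(D^2\cdot\Theta)(L^2\cdot\Theta)\leq(D\cdot\alpha)^2$.
\end{enumerate}

\noindent For a torsion-free sheaf $\cV$ we set
$$q(\cV):=\big(c_1(\cV)^2-2\,\hc_2(\cV^{**})\big)\cdot\Theta.$$
With this notation, (C1) reads $q(\cV)\leq q(\cV')+q(\cQ)$. The next estimate
is the usual first step in Miyaoka's method.

\begin{lemma}\label{squares}
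If $\cV$ is torsion-free with slopes $\mu_1,\dots,\mu_r$, then
$$(L^2\cdot\Theta)\,q(\cV)\leq\mu_1^2+\dots+\mu_r^2.$$
\end{lemma}

\begin{proof}
By (C1) and induction on the length of the Harder--Narasimhan filtration, we
may assume that $\cV$ is semistable, of slope $\mu$. Then (C2) gives
$q(\cV)\leq\frac1r\,c_1(\cV)^2\cdot\Theta$. By (C3), the right-hand side is at
most $r\mu^2/(L^2\cdot\Theta)$.
\end{proof}

\noindent It can be improved for sheaves of a special form.

\begin{lemma}\label{split}
Let $0\to\cO_X\to\cG\to\cF\to0$ be a locally split exact sequence, with $\cF$
reflexive of rank one. If $\mu_1\geq\mu_2$ are the slopes of $\cG$, then
$$(L^2\cdot\Theta)\,q(\cG)\leq(\mu_1-\mu_2)^2.$$
\end{lemma}

\begin{proof}
By (C1) we have $\hc_2(\cG)\cdot\Theta=0$, hence
$q(\cG)=c_1(\cG)^2\cdot\Theta$. If $\cG$ is semistable, this number is
non-positive by (C2). Otherwise, let $G_1,G_2$ be the first Chern classes of
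the two Harder--Narasimhan quotients. Applying (C1) to this filtration gives
$G_1\cdot G_2\cdot\Theta\leq0$. Therefore
$$q(\cG)=(G_1+G_2)^2\cdot\Theta\leq(G_1-G_2)^2\cdot\Theta,$$
and we conclude by (C3).
\end{proof}

\subsection{The canonical extension}

Fix $m>0$ such that $M:=\cO_X(-mK_X)$ is a line bundle. We realize $\cE$ as
the Atiyah algebra of $M$. Its local sections are the $\bC$-linear operators
$\xi:M\to M$ for which there is a derivation $v$ of $\cO_X$ with
$$\xi(fs)=f\,\xi(s)+v(f)\,s.$$
The symbol map $\xi\mapsto v$ gives an exact sequence
\begin{equation}\label{atiyah}
0\to\cO_X\to\cE\to T_X\to0,
\end{equation}
which splits wherever $M$ is trivial. So $\cE$ is reflexive of rank $n+1$, with
$c_1(\cE)=c_1(X)$ and $\hc_2(\cE)\cdot\Theta=\hc_2(X)\cdot\Theta$.

The commutator of operators is a Lie bracket on $\cE$, and the symbol map
respects brackets. If $\cG\subset\cE$ is saturated, the bracket induces an
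$\cO_X$-linear map
\begin{equation}\label{bracket}
\textstyle\bigwedge^2\cG\to\cE/\cG,
\end{equation}
which vanishes exactly when $\cG$ is a subalgebroid. Since $\cE/\cG$ is
torsion-free, this is automatic in rank one. For the same reason, either
$\cG\cap\cO_X=0$ or $\cO_X\subset\cG$.

\begin{lemma}\label{nef}
If $-K_X$ is nef, then all the slopes of $\cE$ are non-negative.
\end{lemma}

\begin{proof}
Ou's theorem \cite[Theorem 1.3]{Ou} applies to a $\bQ$-factorial log canonical
projective variety with nef anticanonical divisor. It says that every
torsion-free quotient of the tangent sheaf has non-negative degree on products
of nef divisors. Applying it to a small $\bQ$-factorialization of $X$, which
exists by \cite[Corollary 1.4.3]{BCHM}, we get $\mu_{\alpha,\min}(T_X)\geq0$.
By \eqref{atiyah}, the same holds for $\cE$.
\end{proof}

\section{Subalgebroids with positive slopes}

\subsection{Two results on foliations}

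A foliation is a saturated subsheaf $\cF$ of the tangent sheaf which is closed
under the Lie bracket. Its canonical class is $K_\cF=-c_1(\cF)$. We need two
theorems of Campana and P\u aun. The first one extends a criterion of Bogomolov
and McQuillan to movable classes.

\begin{theorem}[{\cite[Theorem 1.1]{CP2}}]\label{alg}
Let $\cF$ be a foliation on a projective manifold $V$. If
$\mu_{\beta,\min}(\cF)>0$ for some movable class $\beta$, then $\cF$ is induced
by a dominant rational map $V\dashrightarrow Y$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.11]{CP1}, \cite[\S3]{CP2}; see also
\cite[\S4]{Dr}}]\label{semipos}
Let $g:V\to Y$ be a surjective morphism with connected fibres between
projective manifolds, and let $\cF$ be the foliation it induces. Let $\Delta$
be a $\bQ$-divisor on $V$ with simple normal crossing support and coefficients
in $[0,1]$. If $K_\Lambda+\Delta|_\Lambda$ is pseudo-effective for the general
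fibre $\Lambda$ of $g$, then $K_\cF+\Delta$ is pseudo-effective.
\end{theorem}

\subsection{Reduction to the leaves}

The general leaf of a subalgebroid will carry the following data.

\begin{enumerate}
\item[(L1)] A projective manifold $\Lambda$, a reduced simple normal crossing
divisor $P$ on it (possibly zero), and a nef $\bQ$-divisor $A$.
\smallskip
\item[(L2)] The divisor $A$ is numerically equivalent to a $\bQ$-divisor
supported on $P$, not necessarily effective.
\smallskip
\item[(L3)] We have $K_\Lambda+A\equiv E$, where $E$ is a $\bQ$-divisor
supported on $P$ whose coefficients are all at least $\varepsilon-1$.
\end{enumerate}

\begin{lemma}\label{curve}
Assume {\rm(L1)--(L3)}, with $\dim\Lambda=1$. Then
$K_\Lambda+P+\frac1{1+\varepsilon}A$ has non-negative degree.
\end{lemma}

\begin{proposition}\label{surface}
Assume {\rm(L1)--(L3)}, with $\dim\Lambda=2$ and $\varepsilon=1$. Then
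$K_\Lambda+P+\frac56A$ is pseudo-effective.
\end{proposition}

\noindent We postpone the proofs to Section \ref{leaves}, and first deduce
Theorem \ref{slope}.

\begin{proof}[Proof of Theorem \ref{slope}]
Put $\tau=\frac1{1+\varepsilon}$ in case (1), and $\tau=\frac56$ in case (2).

\smallskip
\noindent$\bullet$ \emph{The foliation.} Since $\cG\cap\cO_X=0$, the symbol map
embeds $\cG$ in $T_X$. The saturation $\cF$ of the image is a foliation of the
same rank as $\cG$. Let $Z\geq0$ be the Weil divisor of zeros of
$\det\cG\to\det\cF$. Then
\begin{equation}\label{c1G}
c_1(\cG)=-K_\cF-Z.
\end{equation}
If $\cQ$ is a non-zero torsion-free quotient of $\cF$, the image of $\cG$ in
$\cQ$ has full rank and positive degree. Hence $\mu_{\alpha,\min}(\cF)>0$. By
\S\ref{slopes} we may apply Theorem \ref{alg} on a resolution of $X$. So $\cF$
is induced by a dominant rational map $\varphi:X\dashrightarrow Y$. We take $Y$
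smooth and projective, and $\varphi$ with irreducible general fibre. If
$\cF=T_X$, then $Y$ is a point.

\smallskip
\noindent$\bullet$ \emph{The connection.} Let $X^\circ\subset X_{\rm reg}$ be
the open set where $\varphi$ is defined, $\cG$ is locally free and $\cF$ is a
subbundle of $T_X$. Its complement has codimension at least two. On
$U:=X^\circ\setminus\operatorname{Supp}Z$ the symbol map $\cG\to\cF$ is an
isomorphism. Its inverse $v\mapsto\nabla_v$ is $\cO_U$-linear and respects
brackets. In other words, $\nabla$ is a flat connection on $M|_U$ along $\cF$.

Choose a resolution $\pi:\wt X\to X$ which is an isomorphism over $U$, such that
$g:=\varphi\circ\pi$ is a morphism and $\wt P:=\wt X\setminus\pi^{-1}(U)$ is a
simple normal crossing divisor. All $\pi$-exceptional divisors are components
of $\wt P$, and
\begin{equation}\label{push}
\pi_*\wt P=Z_{\rm red}\leq Z.
\end{equation}
Put $\wt A:=-\pi^*K_X$ and write $K_{\wt X}+\wt A=\wt E$, where $\wt E$ is
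$\pi$-exceptional. The coefficients of $\wt E$ are at least $\varepsilon-1$.

Let $\Lambda$ be a general fibre of $g$, and let $P,A,E$ be the restrictions of
$\wt P,\wt A,\wt E$ to $\Lambda$. Generic smoothness on the strata of $\wt P$
gives (L1), and together with adjunction it gives (L3). The connection $\nabla$
restricts to a flat connection on $\pi^*M|_{\Lambda\setminus P}$. So the class
of $A$ lies in the kernel of
$$H^2(\Lambda,\bQ)\to H^2(\Lambda\setminus P,\bQ).$$
This kernel is spanned by the classes of the components of $P$, which proves
(L2).

\smallskip
\noindent$\bullet$ \emph{Semipositivity.} By Lemma \ref{curve} or Proposition
\ref{surface}, the divisor $K_\Lambda+P+\tau A$ is pseudo-effective. Let
$\wt H$ be ample on $\wt X$, and let $t\geq\tau$ and $\eta>0$ be rational. The
divisor $t\wt A+\eta\wt H$ is ample. It is therefore $\bQ$-linearly equivalent
to an effective $\bQ$-divisor $B$ such that $\wt P+B$ has simple normal
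crossing support and coefficients in $[0,1]$.

Let $\wt\cF$ be the foliation induced by $g$. Theorem \ref{semipos} shows that
$K_{\wt\cF}+\wt P+B$ is pseudo-effective. We intersect it with the movable
class $\pi^*\alpha$, and we let $t\to\tau$ and $\eta\to0$. This gives
$$(K_\cF+\pi_*\wt P-\tau K_X)\cdot\alpha\geq0.$$
By \eqref{c1G} and \eqref{push}, we obtain
$c_1(\cG)\cdot\alpha\leq\tau\,c_1(X)\cdot\alpha$.
\end{proof}

\section{Pseudo-effective thresholds on curves and surfaces}\label{leaves}

\subsection{Proof of Lemma \ref{curve}}

If $\deg(K_\Lambda+P)\geq0$ there is nothing to prove. So let $\Lambda=\bP^1$
and $\deg P\leq1$. If $P=0$, then (L2) and (L3) give $\deg K_\Lambda=0$, which
is false. Hence $P$ is one point, and (L3) gives
$\deg A=2+\deg E\geq1+\varepsilon$. Since $\deg(K_\Lambda+P)=-1$, the lemma
follows.\qed

\subsection{Proof of Proposition \ref{surface}}

Here $E$ is effective. We assume that $D:=K_\Lambda+P+\frac56A$ is not
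pseudo-effective, and we derive a contradiction.

\smallskip
\noindent\emph{Step 1. Reduction to Picard number one.} Since $A$ is nef, every
$D$-negative extremal ray is $(K_\Lambda+P)$-negative and can be contracted. On
surfaces, the image of a nef divisor under a birational contraction is nef. We
can therefore run a $D$-minimal model program, and each of its steps is a step
of a $(K_\Lambda+P)$-minimal model program. It produces a birational morphism
$\sigma:\Lambda\to S$.

Denote by $P',A',E'$ the images of $P,A,E$ on $S$. The pair $(S,P')$ is
$\bQ$-factorial and dlt. The divisor $A'$ is nef and numerically equivalent to
a divisor supported on $P'$. Finally $K_S+A'\equiv E'$, where $E'$ is effective
and supported on $P'$. As $D$ is not pseudo-effective, $S$ carries a Mori
fibration on whose fibres $-\sigma_*D$ is ample.

Suppose that the base of this fibration is a curve, and let $f\simeq\bP^1$ be a
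general fibre. Then $A'\cdot f=2+E'\cdot f\geq2$. In particular $f$ meets $P'$,
and
$$\sigma_*D\cdot f\geq-2+1+\tfrac53>0.$$
This is impossible. So $S$ has Picard number one, and $-\sigma_*D$ is ample.

\smallskip
\noindent\emph{Step 2. The boundary is irreducible.} The divisor
$N:=-(K_S+P')$ is ample, and $A'\equiv N+P'+E'$. Thus $A'$ is ample, which
forces $P'\neq0$. We have $-6\,\sigma_*D\equiv N-5(P'+E')$. So for a component
$C$ of $P'$,
\begin{equation}\label{five}
N\cdot C>5\,(P'+E')\cdot C.
\end{equation}
The curve $C$ is smooth because the pair is dlt. By adjunction, $C\simeq\bP^1$
and $N\cdot C\leq2$.

Any other component of $P'$ meets $C$, because the Picard number is one. It
does so at smooth points of $S$, because the pair is dlt. The right-hand side
of \eqref{five} would then be at least $5$, which is impossible. Hence $P'=C$,
and $E'=(a-1)C$ for some $a\geq1$. With $s:=C^2>0$, the inequality \eqref{five}
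becomes
\begin{equation}\label{contra}
N\cdot C>5as.
\end{equation}

\smallskip
\noindent\emph{Step 3. Local inequalities.} The pair $(S,C)$ is plt. Let
$x_1,\dots,x_\ell$ be the singular points of $S$ lying on $C$. By the
classification of plt surface pairs (cf.\ \cite[Theorem 4.15]{KM}), the germ of
$(S,C)$ at $x_i$ is analytically the quotient of $(\bC^2,\{v=0\})$ by the
action
$$(u,v)\mapsto(\zeta u,\zeta^{q_i}v),\qquad\zeta^{r_i}=1,$$
where $0<q_i<r_i$ are coprime. Put $\theta_i:=q_i/r_i$. Adjunction gives
\begin{equation}\label{adj}
N\cdot C=2-\sum_{i=1}^\ell\Big(1-\frac1{r_i}\Big).
\end{equation}

The germ at $x_i$ is toric. Its cone is the first quadrant, and its lattice is
$$\bZ^2+\bZ\,(1/r_i,\theta_i)=
\{(j/r_i,\,y)\ :\ j\in\bZ,\ y-j\theta_i\in\bZ\}.$$
The curve $C$ corresponds to the vector $(0,1)$. The monomial valuation attached
to a lattice vector $(j/r_i,y)$ of the quadrant takes the value $y$ on $C$. Its
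log discrepancy with respect to $S$ is $j/r_i+y$.

On the minimal resolution, the strict transform of $C$ meets exactly one
exceptional curve over $x_i$, transversally. This curve corresponds to
$(1/r_i,\theta_i)$, so it has coefficient $\theta_i$ in the pull-back of $C$.
Since the strict transform has integral self-intersection,
\begin{equation}\label{cong}
s-(\theta_1+\dots+\theta_\ell)\in\bZ.
\end{equation}

Since $A$ is nef, the negativity lemma gives $\sigma^*A'=A+G$, with $G$
effective and $\sigma$-exceptional. Consequently
$$\sigma^*(K_S-E')=K_\Lambda-(E+G).$$
Indeed, both sides are numerically equivalent to $-\sigma^*A'$, and they have
the same image on $S$. Now $\Lambda$ is smooth and $E+G$ is effective. So all
the log discrepancies of the sub-pair $(S,-E')=(S,(1-a)C)$ are at least $1$.
For the monomial valuations at $x_i$, this says:
\begin{equation}\label{local}
ay+\frac j{r_i}\geq1\qquad
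\text{whenever } j\in\bZ_{\geq0},\ y>0,\ y-j\theta_i\in\bZ.
\end{equation}
Note that \eqref{local} is also true for $r_i=1$ and $\theta_i=0$, because
$a\geq1$.

\smallskip
\noindent\emph{Step 4. Three singular points.} Assume $\ell\geq3$. Since
\eqref{adj} is positive, we have $\ell=3$. Up to order, $(r_1,r_2,r_3)$ is one
of
$$(2,2,k),\quad(2,3,3),\quad(2,3,4),\quad(2,3,5),$$
and $N\cdot C$ equals $\frac1k,\frac16,\frac1{12},\frac1{30}$ respectively. In
each case $N\cdot C\leq2/r$, where $r$ is the least common multiple of the
$r_i$. By \eqref{cong} we have $s\geq1/r$. So $N\cdot C\leq2s$, which
contradicts \eqref{contra}.

\smallskip
\noindent\emph{Step 5. At most two singular points.} After adding smooth points
of $C$, with $r_i=1$ and $\theta_i=0$, we may assume that $\ell=2$. We order
the points so that $r_1\leq r_2$, and we put $\rho:=r_2/r_1$. Since
$r_1\theta_1$ and $r_2\theta_2$ are integers, \eqref{cong} gives
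$$r_1s-r_1\theta_2\in\bZ,\qquad r_2s-(r_2-r_1)\theta_1\in\bZ.$$
We may therefore apply \eqref{local} at $x_2$ with $(j,y)=(r_1,r_1s)$, and at
$x_1$ with $(j,y)=(r_2-r_1,r_2s)$. We obtain
\begin{equation}\label{two}
ar_2s\geq\rho-1,\qquad ar_2s\geq2-\rho.
\end{equation}
Add three times the first inequality to twice the second. By \eqref{adj}, the
result is
$$5as\geq\frac{1+\rho}{r_2}=\frac1{r_1}+\frac1{r_2}=N\cdot C.$$
This contradicts \eqref{contra}, and Proposition \ref{surface} is proved.\qed

\begin{remark}
When $S$ is toric and $a=1$, the inequalities \eqref{two} amount to the known
bounds $\frac12$ and $\frac13$ for the two largest normalized weights of a
canonical fake weighted projective space, cf.\ \cite{Kas}. What matters above
is that they involve only the singularities along $C$, so that $S$ need not be
toric.
\end{remark}

\section{Proof of the Chern class inequalities}

Let $X$ be $\varepsilon$-lc, with $-K_X$ nef. By multilinearity and continuity,
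we may assume that the $H_i$ are ample. We fix an ample divisor $H$ and a
rational number $\delta>0$. We use the notation of \S\ref{chern}, with
$L:=-K_X+\delta H$, and we put $d:=c_1(X)\cdot\alpha$. Then
\begin{equation}\label{d}
0\leq d\leq L^2\cdot\Theta,\qquad
\lim_{\delta\to0}d=c_1(X)^2\cdot\Theta.
\end{equation}
The number
$$q(\cE)=\big(c_1(X)^2-2\,\hc_2(X)\big)\cdot\Theta$$
does not depend on $\delta$. Let $\mu_1\geq\dots\geq\mu_{n+1}$ be the slopes of
$\cE$. Their sum is $d$, and they are non-negative by Lemma \ref{nef}.

\begin{lemma}\label{first}
We have $\mu_1\leq d/(1+\varepsilon)$.
\end{lemma}

\begin{proof}
Suppose not. Then $\mu_1>d/2$, hence $\mu_1>\mu_2\geq0$. The maximal
destabilizing subsheaf $\cG$ of $\cE$ thus has rank one, so it is a
subalgebroid. It has positive degree, so it differs from the saturated subsheaf
$\cO_X$. Hence $\cG\cap\cO_X=0$, and Theorem \ref{slope}(1) gives a
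contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{eps}}

If $\mu_1\leq d/2$, then $\sum\mu_i^2\leq\mu_1d\leq d^2/2$. If $\mu_1\geq d/2$,
we use the bound $\sum\mu_i^2\leq\mu_1^2+(d-\mu_1)^2$, which is increasing in
$\mu_1$ on this range. By Lemma \ref{first}, in both cases
$$\sum\mu_i^2\leq\frac{1+\varepsilon^2}{(1+\varepsilon)^2}\,d^2.$$
Lemma \ref{squares} and \eqref{d} now give
$q(\cE)\leq\frac{1+\varepsilon^2}{(1+\varepsilon)^2}\,d$. Letting $\delta\to0$,
we obtain
$$\hc_2(X)\cdot\Theta\geq
\frac{\varepsilon}{(1+\varepsilon)^2}\,c_1(X)^2\cdot\Theta,$$
as required.\qed

\subsection{Proof of the inequality in Theorem \ref{main}}

Now $\varepsilon=1$, so that $\mu_1\leq d/2$. We claim that
\begin{equation}\label{claim}
(L^2\cdot\Theta)\,q(\cE)\leq\tfrac7{18}\,d^2.
\end{equation}

\noindent$\bullet$ \emph{Assume that $\mu_1+\mu_2\leq5d/6$.} The sequence
$(\mu_i)$ is then majorized by $(d/2,d/3,d/6,0,\dots,0)$. By convexity of the
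square function,
$$\sum\mu_i^2\leq\Big(\frac14+\frac19+\frac1{36}\Big)d^2=\frac7{18}\,d^2.$$
So \eqref{claim} follows from Lemma \ref{squares}.

\smallskip
\noindent$\bullet$ \emph{Assume that $\mu_1+\mu_2>5d/6$.} Then $d>0$, and
$$\frac d3<\mu_2\leq\mu_1\leq\frac d2,\qquad
\mu_3+\dots+\mu_{n+1}<\frac d6.$$
In particular $\mu_2>\mu_3$. So the Harder--Narasimhan filtration of $\cE$ has
a step $\cG$ of rank two, with slopes $\mu_1,\mu_2$. The sheaf
$\bigwedge^2\cG$ has rank one, and modulo torsion its degree is
$$\mu_1+\mu_2>\mu_3=\mu_{\alpha,\max}(\cE/\cG).$$
The map \eqref{bracket} therefore vanishes, and $\cG$ is a subalgebroid.

Since $\mu_{\alpha,\min}(\cG)>0$ and $c_1(\cG)\cdot\alpha>5d/6$, Theorem
\ref{slope}(2) rules out $\cG\cap\cO_X=0$. Hence $\cO_X\subset\cG$. The
quotient $\cG/\cO_X$ is saturated in $T_X$, so it is reflexive. Moreover $\cO_X$
is locally a direct summand of $\cE$, hence of $\cG$. We can thus apply Lemma
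\ref{split} to $\cG$, and Lemma \ref{squares} to $\cE/\cG$. With (C1), we get
$$(L^2\cdot\Theta)\,q(\cE)\leq(\mu_1-\mu_2)^2+\sum_{i\geq3}\mu_i^2
\leq\frac{d^2}{36}+\frac{d^2}{36}.$$
This proves \eqref{claim} in the second case too.

\smallskip
By \eqref{claim} and \eqref{d} we have $q(\cE)\leq\frac7{18}\,d$. Letting
$\delta\to0$ gives
$2\,\hc_2(X)\cdot\Theta\geq\frac{11}{18}\,c_1(X)^2\cdot\Theta$, which is
\eqref{ineq}.\qed

\section{Optimality and terminal weak Fano varieties}

Let $W=\bP(w_0,\dots,w_n)$ be a well-formed weighted projective space. The
orbifold Euler sequence gives
\begin{equation}\label{wps}
R(W):=\frac{c_1(W)^n}{\hc_2(W)\cdot c_1(W)^{n-2}}
=\frac{2\,(\sum w_i)^2}{(\sum w_i)^2-\sum w_i^2}.
\end{equation}

\subsection{Sharpness of the constants}

\begin{example}
The surface $S=\bP(1,2,3)$ has two singular points, of types $A_1$ and $A_2$.
We have $c_1(S)^2=6$ and $\hc_2(S)=11/6$. The product $X=S\times\bP^{n-2}$ is a
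canonical Fano variety of dimension $n$. Take each $H_i$ to be the pull-back of
a hyperplane of $\bP^{n-2}$. Their intersection is a fibre $S\times\{p\}$, with
trivial normal bundle. So both sides of \eqref{ineq} equal $6$. This completes
the proof of Theorem \ref{main}.
\end{example}

\begin{example}\label{cone}
For $m\geq2$, the surface $W=\bP(1,1,m)$ is $\varepsilon$-lc with
$\varepsilon=2/m$, and
$$R(W)=\frac{(m+2)^2}{2m+1}
=\frac1{1+\varepsilon/4}\cdot\frac{(1+\varepsilon)^2}{\varepsilon}.$$
Products with $\bP^{n-2}$ give the same ratio in dimension $n$. So the constant
of Theorem \ref{eps} is asymptotically optimal as $\varepsilon\to0$.
\end{example}

\subsection{Proof of Corollary \ref{terminal}}

The upper bound is Theorem \ref{main} with $H_i=-K_X$.

For the lower bounds, suppose that $W$ is canonical and smooth in codimension
two. By \cite[Corollary 1.4.3]{BCHM}, there is a crepant projective birational
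morphism $X\to W$ with $X$ terminal. Then $X$ is weak Fano, and the morphism is
an isomorphism over $W_{\rm reg}$. A general complete intersection of $n-2$
pluri-anticanonical divisors is a surface contained in $W_{\rm reg}$. Hence $X$
and $W$ have the same numbers $c_1^n$ and $c_2\cdot c_1^{n-2}$, and
$b_n\geq R(W)$. It remains to choose $W$.

\smallskip
\noindent$\bullet$ For $n=3$, take $W=\bP(1,3,7,11)$. It has three singular
points, of types
$$\tfrac13(1,1,2),\qquad\tfrac17(1,3,4),\qquad\tfrac1{11}(1,3,7).$$
The first two are terminal. The third is a Gorenstein quotient singularity,
hence canonical. By \eqref{wps}, $R(W)=121/38>3$. Explicitly,
$c_1(X)^3=968/21$ and $c_1(X)\cdot c_2(X)=304/21$.

\smallskip
\noindent$\bullet$ For $n\geq4$, put $m=n-1$ and take $W=\bP(1^m,2m,3m)$, where
$1^m$ stands for $m$ weights equal to $1$. Each weight divides the sum $6m$ of
the weights. So $W$ is Gorenstein, hence canonical. Its singular locus lies in
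the common zero set of the coordinates of weight one, which has codimension
$m\geq3$. We find $R(W)=72m/(23m-1)>3$.

\smallskip
\noindent$\bullet$ For $n\geq5$, put $m=n-2$ and take $W=\bP(1^m,6m,14m,21m)$.
The sum of the weights is $42m$. As before, $W$ is Gorenstein and smooth in
codimension two. We find $R(W)=3528m/(1091m-1)>3528/1091$.\qed

\medskip
The last two families are built on the first terms of Sylvester's sequence
$2,3,7,43,\dots$, defined by $s_1=2$ and $s_{k+1}=s_k(s_k-1)+1$. This suggests
a more precise statement for the anticanonical polarization.

\begin{question}
Let $W_n$ be the weighted projective space whose weights are proportional to
$1/s_1,\dots,1/s_n,1/(s_{n+1}-1)$. Does every canonical weak Fano variety $X$
of dimension $n$ satisfy
$c_1(X)^n\leq R(W_n)\,\hc_2(X)\cdot c_1(X)^{n-2}$?
\end{question}

\noindent Theorem \ref{main} answers this for $n=2$. For $n=3$ the proposed
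constant is $R(\bP(1,6,14,21))=1764/545=3.236\ldots$.

\end{document}
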